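\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\Lb}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{Local models for the Witt vector\\ affine Grassmannian}
\author{Claude}
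\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with ring of integers $\O_F$,
uniformizer $\pi$ and residue field $\Fq$. In [PR], Pappas and Rapoport
studied the local models of Shimura varieties attached to $GL_d$ over $F$,
where $F$ is totally ramified of degree $e$ over a base field. A point of the
special fiber is a lattice lying between a fixed lattice $\Lambda$ and
$\pi^e\Lambda$. As $\O_F/\pi^e$ is a truncated polynomial ring, the special
fiber is a Schubert variety in the affine Grassmannian of equal
characteristic. Letting $F$ vary, they obtained two theorems on these
Schubert varieties ([PR], Theorems B and C).

\begin{enumerate}
\item[(a)] Each of them is the special fiber of a normal flat projective
scheme over a ring of $p$-adic integers, whose generic fiber is a product of
Grassmannians.
\item[(b)] Their singularities are smoothly equivalent to singularities of
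nilpotent orbit closures for general linear groups.
\end{enumerate}

For a fixed field $F$ this reaches only finitely many relative positions of
lattices, and for $F=\Q_p$ only the minuscule ones. The lattices in arbitrary
position are parametrized by the Witt vector affine Grassmannian $\Gr$ of
Zhu [Z] and Bhatt--Scholze [BS]. Its Schubert varieties $\Gr_{\le\lambda}$
are perfections of projective varieties, and their $\ell$-adic sheaf theory
is the same as in equal characteristic ([Z], [Ba], [YZ]).

In this paper we determine what becomes of (a) and (b) for these varieties.
We show that (a) holds for all of them, over $\O_F$ itself, and that (b)
fails for every $F$.

Let us begin with (a). Let $G$ be a split reductive group over $\O_F$. A
minuscule coweight $\mu$ defines a flag variety $G/P_\mu$. Let $W_n$ be the
functor of ramified Witt vectors of length $n$ on $\O_F$-algebras, and put
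\begin{equation}
J_nG(R)=G(W_n(R)).
\end{equation}
This is a smooth group scheme over $\O_F$. Its generic fiber is $G_F^n$, and
its special fiber is the Greenberg transform of $G$ modulo $\pi^n$. Our first
result is the following (Theorem \ref{model}).

\bigskip\noindent
{\bf Theorem A:} {\it Let $\lambda=\mu_1+\dots+\mu_n$ be a sum of dominant
minuscule coweights. There is a normal flat projective $\O_F$-scheme $M$ with
an action of $J_nG$ such that:
\begin{enumerate}
\item[(i)] The generic fiber of $M$ is $G/P_{\mu_1}\times\dots\times
G/P_{\mu_n}$.
\item[(ii)] The special fiber $\overline M$ is geometrically integral, and
its perfection is $\Gr_{\le\lambda}$.
\item[(iii)] There is a morphism $\M\to M$ from a smooth proper
$\O_F$-scheme which is an isomorphism on generic fibers, and which induces
the convolution morphism on the perfections of the special fibers.
\end{enumerate}}

For $GL_d$ every dominant coweight is such a sum. Hence every Witt vector
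Schubert variety for $GL_d$ has a model of finite type which lifts to a
product of Grassmannians in characteristic zero. The deformation of
$\Gr_{\le\lambda}$ available so far is the one of [SW], which is a v-sheaf and
in general not a scheme. In [PR] the factors of the generic fiber are indexed
by the embeddings of $F$. Here they are indexed by the ghost components of a
Witt vector, and so their number is unbounded.

The scheme $\M$ is an analogue of the splitting models of [PR], [PR2]. It is
built with the divided Frobenius of the theory of displays, in the form given
by B\"ultel and Pappas [BP]. We contract it to $M$ by combining the
projectivity theorem of [BS] with a theorem of Witaszek [W].

Structures of finite type on varieties of $p$-adic lattices were studied by
Haboush [H] and Kreidl [Kr], and in [Z], Appendix B, and [AGLR], \S3. The
question whether there is a natural one is raised in the introduction of
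[BS]. For the model $\overline M$, the sections of line bundles can be
computed in characteristic zero. For $GL_d$, let $\Lb$ be the $q^{n-1}$-st
power of the determinant line bundle and $V(\kappa)$ the irreducible
representation of highest weight $\kappa$. For sufficiently divisible $j$ we
find (Corollary \ref{sections})
\begin{equation}
\dim H^0(\overline M,\Lb^j)=\prod_{i=1}^n\dim V(jq^{n-i}\mu_i).
\end{equation}
The formula of [PR] for the nearby cycles also carries over (Corollary
\ref{nearby}).

We now turn to (b). Let $k$ be an algebraically closed field of
characteristic $p$, and let $\O$ be any complete discrete valuation ring with
residue field $k$ and uniformizer $\pi$. In the affine Grassmannian of $GL_d$
over $\O$ we consider
\begin{equation}
X_n(\O)=\Gr_{\le(n,0,\dots,0,-n)},
\end{equation}
with the base point $x$ given by the standard lattice. Smooth equivalence is
understood in the sense of perfect schemes (section \ref{flop}). It is implied
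by the usual smooth equivalence of any two models of finite type. The next
result says that the singularities remember the ring (Theorem \ref{torelli}).

\bigskip\noindent
{\bf Theorem B:} {\it Let $d\ge3$, and let $n$ not be a power of $p$. If
$X_n(\O)$ and $X_n(\O')$ are smoothly equivalent at their base points, then
the rings $\O/\pi^n$ and $\O'/\pi'^n$ are isomorphic. If this holds for
infinitely many such $n$, then $\O\simeq\O'$.}

\bigskip
The singularity at $x$ has exactly two small modifications. Their fibers over
$x$ compactify the space of points and the space of hyperplanes of the
projective space over $\O/\pi^n$, and the flop between them records the
incidence relation. The ring is then recovered by the fundamental theorem of
projective geometry.

Theorem B does not yet exclude that $X_n(\O)$ is equivalent at $x$ to some
other nilpotent orbit closure. Call a singularity {\it conical} if it is
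smoothly equivalent to the vertex of a quasi-homogeneous cone. In equal
characteristic all singularities of Schubert varieties are conical [KL]. We
prove (Theorem \ref{noncon}):

\bigskip\noindent
{\bf Theorem C:} {\it Let $d\ge3$, let $n$ not be a power of $p$, and assume
that $p\notin\pi^n\O$. Then the singularity of $X_n(\O)$ at $x$ is not
conical. In particular, it is not smoothly equivalent to a singularity of any
nilpotent orbit closure for a general linear group, or of any Schubert
variety in an affine flag variety of equal characteristic.}

\bigskip
Thus, for $d\ge3$, statement (b) holds for the affine Grassmannian of $GL_d$
over $\O$ if and only if $\O$ has characteristic $p$. For $F=\Q_p$ with $p$
odd, it fails already for the $8$-dimensional variety $\Gr_{\le(2,0,-2)}$.

Our results have the following limits. They concern Schubert varieties, and
we prove nothing new about Shimura varieties. We do not claim that
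$\overline M$ is normal or Cohen--Macaulay, as the special fibers in [PR]
are; for such questions on Witt vector Schubert varieties see [AGLR] and
[CL]. Theorem A says nothing about coweights which are not sums of minuscule
ones. Theorems B and C leave open the case $d=2$ and the case in which $n$ is
a power of $p$.

\bigskip\noindent
{\it Notation:} The special fiber of an $\O_F$-scheme $S$ is written
$\overline S$. We fix a prime $\ell\ne p$, and suppress Tate twists.

\section{The smooth model}\label{smooth}

In this section and the next, $G$ is a split reductive group over $\O_F$,
with a split maximal torus and a Borel subgroup containing it.

We recall the ramified Witt vectors of Drinfeld [D]. For an $\O_F$-algebra
$R$, the $\O_F$-algebra $W_m(R)$ has underlying set $R^m$, and the ghost
components
\begin{equation}
w_i(x_0,\dots,x_{m-1})=\sum_{j\le i}\pi^jx_j^{q^{i-j}},\qquad 0\le i<m,
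\end{equation}
are algebra homomorphisms. They identify $W_m(R)$ with the product ring $R^m$
when $\pi$ is invertible in $R$. The Frobenius $\varphi:W_{m+1}\to W_m$ is an
algebra homomorphism with $w_i\varphi=w_{i+1}$. The shift $V:W_m\to W_{m+1}$
is an isomorphism onto the kernel of $w_0$, and $\varphi V=\pi$. If $R$ is a
perfect $\Fq$-algebra, then $W(R)=\varprojlim W_m(R)$ is the flat
$\pi$-adically complete lift of $R$, we have $W_m(R)=W(R)/\pi^m$, and
$\varphi$ is induced by the $q$-th power map.

On perfect $\Fq$-algebras put $L^+G(R)=G(W(R))$, $LG(R)=G(W(R)[1/\pi])$ and
$\Gr=LG/L^+G$. For a dominant coweight $\lambda$, let $\Gr_\lambda$ be the
$L^+G$-orbit of $\pi^\lambda=\lambda(\pi)$. Its closure $\Gr_{\le\lambda}$ is
the perfection of a geometrically integral normal projective variety of
dimension $\langle2\rho,\lambda\rangle$ ([Z], [BS], and [AGLR], \S3, for
normality).

A coweight $\mu$ is minuscule if $|\langle\alpha,\mu\rangle|\le1$ for all
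roots $\alpha$. In this case let $P_\mu$ be the parabolic subgroup with roots
$\langle\alpha,\mu\rangle\le0$, and $U_\mu$ the vector group with roots
$\langle\alpha,\mu\rangle=1$. The inverse image $K_\mu$ of $P_\mu$ in $L^+G$
is the stabilizer of $\pi^\mu\in\Gr$.

Let $\mu_\bullet=(\mu_1,\dots,\mu_n)$ be a sequence of dominant minuscule
coweights with sum $\lambda$, and put $\mu'_\bullet=(\mu_2,\dots,\mu_n)$. The
convolution variety is given inductively by
\begin{equation}\label{conv}
\Gr_{\mu_\bullet}=L^+G\times^{K_{\mu_1}}\Gr_{\mu'_\bullet},
\end{equation}
where $h\in K_{\mu_1}$ acts on the second factor through
$\pi^{-\mu_1}h\pi^{\mu_1}$. The convolution morphism
\begin{equation}
c:\Gr_{\mu_\bullet}\longrightarrow\Gr_{\le\lambda}
\end{equation}
is surjective and is an isomorphism over $\Gr_\lambda$. Since its target is
normal, its fibers are geometrically connected.

We are going to lift (\ref{conv}) to $\O_F$. For an affine $\O_F$-scheme $S$
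of finite type, the functor $J_mS(R)=S(W_m(R))$ is represented by an affine
$\O_F$-scheme of finite type, the arithmetic jet space of $S$ (comp.\ [Bo]).

\begin{lemma}\label{Phi}
(i) The group scheme $J_mG$ is smooth, with generic fiber $G_F^m$. For
$m\ge1$ the morphism $w_0:J_mG\to G$ is smooth and surjective.

(ii) Let $\mu$ be minuscule and $H^\mu_{m+1}=w_0^{-1}(P_\mu)\subset
J_{m+1}G$. There is a unique homomorphism
$$\Phi_\mu:H^\mu_{m+1}\longrightarrow J_mG$$
which on the generic fiber is given by
$h\mapsto\pi^{-\mu}\varphi(h)\pi^\mu$. On the perfection of the special fiber
it is induced by the homomorphism $K_\mu\to L^+G$ given by the same formula.
\end{lemma}

\begin{proof}
Let $R'\to R$ be a surjection whose kernel has square zero. Then so are
$W_m(R')\to W_m(R)$ and $W_m(R')\to W_m(R)\times_RR'$. The infinitesimal
criterion gives the smoothness assertions in (i). Surjectivity is clear on
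geometric points. The criterion also shows that $J_m$ takes an open immersion
of affine schemes to an \'etale monomorphism, that is, to an open immersion.

For (ii) we follow [BP]. Put $H=H^\mu_{m+1}$, and let
$\Omega=U_\mu P_\mu\subset G$ be the big cell. The open subscheme
$H\cap J_{m+1}\Omega$ of $H$ contains the special fiber, because the Witt
vectors of a field of characteristic $p$ form a local ring. A point of it is
uniquely of the form $u(Vy)\cdot b$. Here $u$ is a linear parametrization of
$U_\mu$, $y$ is a vector with entries in $W_m(R)$, and
$b\in P_\mu(W_{m+1}(R))$. Conjugation by $\pi^{-\mu}$ extends to an
endomorphism $\gamma$ of $P_\mu$ over $\O_F$. We put
$$\Phi_\mu(u(Vy)\cdot b)=u(y)\cdot\gamma(\varphi(b)).$$
Since $\varphi V=\pi$, this agrees with the stated formula when $\pi$ is
invertible in $R$, and also on $K_\mu$. The two definitions glue to a
morphism on $H$. It is unique and is a homomorphism, because $H$ is flat over
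$\O_F$.
\end{proof}

The morphism $J_nG\to G/P_{\mu_1}$ is a torsor under $H^{\mu_1}_n$. It is
locally trivial for the Zariski topology: Teichm\"uller representatives give
a section over the big cell, whose translates under the Weyl group cover
$G/P_{\mu_1}$. We may therefore define a scheme $\M=\M(\mu_\bullet)$ with an
action of $J_nG$ by $\M(\emptyset)=\Spec\O_F$ and
\begin{equation}\label{defM}
\M(\mu_\bullet)=J_nG\times^{H_n^{\mu_1}}\M(\mu'_\bullet),
\end{equation}
where $H_n^{\mu_1}$ acts on $\M(\mu'_\bullet)$ through $\Phi_{\mu_1}$.

\begin{prop}\label{splitting}
(i) $\M$ is smooth and proper over $\O_F$, and $H^i(\overline\M,\O)=0$ for
$i>0$.

(ii) The generic fiber of $\M$ is $G_F^n$-equivariantly isomorphic to
$\prod_iG/P_{\mu_i}$.

(iii) There is an $L^+G$-equivariant isomorphism
$\iota:\Gr_{\mu_\bullet}\to\overline\M^{\,\perf}$.
\end{prop}

\begin{proof}
We use induction on $n$. The scheme $\M$ is a locally trivial fibration over
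$G/P_{\mu_1}$ with fiber $\M(\mu'_\bullet)$. This gives (i), since the
structure sheaf of a flag variety has no higher cohomology.

The generic fiber of $H^{\mu_1}_n$ is $P_{\mu_1}\times G_F^{n-1}$. On it
$\Phi_{\mu_1}$ is the projection to $G_F^{n-1}$ followed by an inner
automorphism. This gives (ii).

By Lemma \ref{Phi} and induction,
$\overline\M^{\,\perf}=L^+G\times^{K_{\mu_1}}\Gr_{\mu'_\bullet}$, where now
$h$ acts through $\varphi(\pi^{-\mu_1}h\pi^{\mu_1})$. The $q$-Frobenius
$\varphi$ is an automorphism of the perfect $\Fq$-scheme $\Gr_{\mu'_\bullet}$,
and $\varphi(gz)=\varphi(g)\varphi(z)$ for $g\in L^+G$. Comparing with
(\ref{conv}), we see that $\iota(g,z)=(g,\varphi(z))$ is the required
isomorphism.
\end{proof}

\section{The flat model}\label{flat}

We use the following case of [W], Theorem 1.2: {\it a line bundle on a proper
$\O_F$-scheme is semiample if its restrictions to the generic fiber and to
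the special fiber are semiample.}

\begin{thm}\label{model}
There is a normal flat projective $\O_F$-scheme $M$ with an action of $J_nG$,
and an equivariant morphism $\nu:\M\to M$ with $\nu_*\O_\M=\O_M$, such that:

(i) $\nu$ is an isomorphism on generic fibers.

(ii) There is an isomorphism $\overline M^{\,\perf}\simeq\Gr_{\le\lambda}$
under which $\overline\nu^{\,\perf}\circ\iota=c$.

(iii) $\overline M$ is geometrically integral.
\end{thm}

\begin{proof}
Choose a projective model of $\Gr_{\le\lambda}$ inside some $\PP^N$. After
composition with a power of Frobenius, $c\circ\iota^{-1}$ comes from a
generically finite morphism $\overline\M\to\PP^N$. Let $\overline\Lb$ be the
pull-back of $\O(1)$. By Proposition \ref{splitting} (i) and Grothendieck's
existence theorem, it lifts to a line bundle $\Lb$ on $\M$.

As $\overline\Lb$ is nef with positive top self-intersection number, the same
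is true of $\Lb$ on the generic fiber. The generic fiber is a flag variety of
$G_F^n$. A nef line bundle on a flag variety is the pull-back of an ample one
on the quotient by a possibly larger parabolic subgroup. Positivity of the top
self-intersection forces the two parabolics to be equal. So $\Lb$ is ample on
the generic fiber, and by Witaszek's theorem $\Lb$ is semiample. We put
\begin{equation}
M=\Proj\bigoplus_{j\ge0}H^0(\M,\Lb^j),
\end{equation}
and let $\nu$ be the natural morphism. Then $M$ is normal, flat and
projective, $\nu_*\O_\M=\O_M$, and (i) holds.

Both $\overline\nu^{\,\perf}\circ\iota$ and $c$ are perfections of proper
surjective morphisms with geometrically connected fibers. For such a morphism
the finite part of the Stein factorization is a universal homeomorphism, and
so becomes an isomorphism on perfections. In both cases a power of
$\overline\Lb$ is the pull-back of an ample line bundle on the target. Hence
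both targets are the $\Proj$ of the ring of sections of $\overline\Lb$ on
$\Gr_{\mu_\bullet}$. This proves (ii).

By (ii) the fibers of $\nu$ over $\Gr_\lambda$ are points, so $\nu$ is an
isomorphism over a neighborhood of the generic point of $\overline M$. Thus
$\overline M$ is geometrically irreducible and generically smooth. It is a
Cartier divisor on a normal scheme, and so has no embedded components. This
proves (iii).

Finally, the composite $J_nG\times\M\to\M\to M$ is constant on the fibers of
$\mathrm{id}\times\nu$, by (i), (ii) and the equivariance of $c$. Since
$J_nG$ is flat, $(\mathrm{id}\times\nu)_*\O=\O$. Hence the composite factors
through $J_nG\times M$, which defines the action.
\end{proof}

The fibers of $\nu$, and therefore $M$, do not depend on the choice of $\Lb$.

\begin{cor}\label{nearby}
The inertia group acts trivially on the complex of nearby cycles $R\psi$ of
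$M$. On the geometric special fiber we have
$$R\psi[\dim\overline M]=IC_{\mu_1}*\dots*IC_{\mu_n}
=\bigoplus_{\kappa\le\lambda}IC_\kappa^{\oplus m_\kappa},$$
where $m_\kappa$ is the multiplicity of the representation of highest weight
$\kappa$ of the dual group in the tensor product of those of highest weights
$\mu_1,\dots,\mu_n$.
\end{cor}

\begin{proof}
As in [PR], the smoothness of $\M$ and the properness of $\nu$ give
$R\psi=R\overline\nu_*\overline\Q_\ell$. Now apply Theorem \ref{model} (ii)
and the geometric Satake equivalence of [Z].
\end{proof}

Let now $G=GL_d$ and $\mu_i=(1^{r_i},0^{d-r_i})$. Then $\Gr_{\mu_\bullet}$
classifies chains of lattices $L_0\supset L_1\supset\dots\supset L_n$, with
$L_0$ the standard lattice and $L_{i-1}/L_i$ a vector bundle of rank $r_i$.
The determinant line bundle $\Lb_{\det}$ of [BS] is ample on
$\Gr_{\le\lambda}$, and $c^*\Lb_{\det}=\bigotimes_i\det(L_{i-1}/L_i)$.

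\begin{cor}\label{sections}
For sufficiently divisible $j$, the line bundle $\Lb_{\det}^{jq^{n-1}}$ comes
from an ample equivariant line bundle $\Lb^j$ on $M$. The space
$H^0(\overline M,\Lb^j)$ is the reduction modulo $\pi$ of a $J_nG$-stable
lattice in the representation
$$V(jq^{n-1}\mu_1)\boxtimes V(jq^{n-2}\mu_2)\boxtimes\dots\boxtimes V(j\mu_n)$$
of $G_F^n$.
\end{cor}

\begin{proof}
Let $\Lb_1$ be the pull-back to $\M$ of the Pl\"ucker bundle on
$G/P_{\mu_1}$. For $i>1$, let $\Lb_i$ be induced through (\ref{defM}) by the
equivariant line bundle $\Lb_{i-1}$ on $\M(\mu'_\bullet)$. On the generic
fiber $\Lb_i$ is the Pl\"ucker bundle of the $i$-th factor. Each step in the
definition of $\iota$ involves one Frobenius, so
$\iota^*\Lb_i=\det(L_{i-1}/L_i)^{q^{i-1}}$. We may therefore take a power of
$\Lb=\bigotimes_i\Lb_i^{q^{n-i}}$ in the proof of Theorem \ref{model}. The
assertion follows from the Borel--Weil theorem on the generic fiber and
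Serre's vanishing theorem on $M$.
\end{proof}

\begin{Remark}
Let $d=n=2$ and $r_1=r_2=1$. Then $\Lb$ has bidegree $(q,1)$ on
$\PP^1\times\PP^1$. The surface $\overline\M$ is ruled over $\PP^1$, and
$\Lb$ has degree $1$ on its fibers and degree $0$ on the contracted section.
This section therefore has self-intersection $-2q$, and $\overline M$ is the
cone over a rational normal curve of degree $2q$. The corresponding special
fiber in [PR] is the quadric cone.
\end{Remark}

\section{A flop in the affine Grassmannian}\label{flop}

In the rest of the paper $k$ is an algebraically closed field of
characteristic $p$, and $\O$ is a complete discrete valuation ring with
residue field $k$ and uniformizer $\pi$. We fix $d\ge3$ and an integer $n$
which is not a power of $p$; in particular $n\ge2$.

Unless we speak of a model, all varieties are now perfections of varieties
over $k$. This includes $\A^a$, $\PP^a$ and $\Gm$. A variety is {\it smooth}
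if it is locally \'etale over some $\A^a$. Two pointed varieties $(S,s)$ and
$(S',s')$ are {\it smoothly equivalent} if, for some $a$ and $a'$, the points
$(s,0)\in S\times\A^a$ and $(s',0)\in S'\times\A^{a'}$ have a common \'etale
neighborhood. This says that they are related by perfectly smooth morphisms
in the sense of [Z], Appendix A.

Divisors on a normal variety are defined by means of a normal model of finite
type. The groups $\Cl_\Q$ and $\Pic_\Q$, ampleness, $\Q$-factoriality and the
\'etale site do not depend on the model. A projective birational morphism of
normal varieties descends to such a morphism of normal models, and the model
of the target may be prescribed. We call it a {\it small modification} if it
is not an isomorphism and contracts no divisor.

Let $\Lambda=\O^d$, and write $A\subset_jB$ for an inclusion of lattices of
colength $j$. We put
\begin{equation}
Z_n=\{A\subset_n\Lambda\},\qquad Z_n^*=\{B\supset_n\Lambda\}.
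\end{equation}
These are the Schubert varieties for $(n,0,\dots,0)$ and $(0,\dots,0,-n)$, of
dimension $n(d-1)$. Their open orbits $Z^\circ$ and $Z^{*\circ}$ are the loci
where $\Lambda/A$, resp.\ $B/\Lambda$, is cyclic. The variety $X_n=X_n(\O)$
consists of the lattices $L$ such that $L\cap\Lambda$ has the same colength
$j$ in $L$ and in $\Lambda$, with $j\le n$. Let $X^{(j)}$ be the locus with
given $j$. It is open in $X_j$, and has dimension $2j(d-1)$. Let
\begin{equation}
Y_n=\{(A,L);\ \Lambda\supset_nA\subset_nL\},\qquad
Y_n^*=\{(B,L);\ \Lambda\subset_nB\supset_nL\}.
\end{equation}
We omit the index $n$ when possible. Trivializing $A$, resp.\ $B$, locally,
we see that $Y$ and $Y^*$ are locally isomorphic to $Z\times Z^*$. They are
normal and irreducible, and we have projective morphisms
\begin{equation}
Y\stackrel f\longrightarrow X\stackrel{f^*}\longleftarrow Y^*.
\end{equation}
Their fibers over the base point $x=\Lambda$ are $Z$ and $Z^*$. Passage to
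dual lattices is an automorphism of $(X,x)$ which exchanges $Y$ and $Y^*$.

The fiber of $f$ over $L\in X^{(j)}$ is
$\{A\subset_{n-j}L\cap\Lambda\}\simeq Z_{n-j}$. Hence $f$ is an isomorphism
over $X^{(n)}$, and $f^{-1}(X^{(j)})$ has codimension $(n-j)(d-1)$. As
$d\ge3$, the morphisms $f$ and $f^*$ are small modifications. Let
$\Gamma\subset Y\times_XY^*$ be the closure of $X^{(n)}$, and let
$\Gamma_x\subset Z\times Z^*$ be its fiber over $x$.

\begin{lemma}\label{incidence}
A point $(A,B)$ of $Z^\circ\times Z^{*\circ}$ lies in $\Gamma_x$ if and only
if $\pi^nB\subset A$.
\end{lemma}

\begin{proof}
Over $X^{(n)}$ we have $A=L\cap\Lambda$ and $B=L+\Lambda$. So
$B/A=L/A\oplus\Lambda/A$ is killed by $\pi^n$, and this is a closed
condition. Conversely, let $\pi^nB\subset A$. In a suitable basis of
$\Lambda$,
$$A=\langle e_1,\pi^ne_2,e_3,\dots,e_d\rangle,\qquad
B=\langle\pi^{-n}e_1,e_2,\dots,e_d\rangle.$$
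For $t\in\A^1$ put $L_t=A+\O\cdot(e_2+[t]\pi^{-n}e_1)$, where $[t]$ is the
Teichm\"uller representative. Then $L_0=\Lambda$, while $L_t\cap\Lambda=A$
and $L_t+\Lambda=B$ for $t\ne0$.
\end{proof}

The following lemma is where we use that $n$ is not a power of $p$.

\begin{lemma}\label{smoothlocus}
The smooth loci of $Z$ and $Z^*$ are $Z^\circ$ and $Z^{*\circ}$. The smooth
locus of $Y\times\A^a$ is the locus where both $\Lambda/A$ and $L/A$ are
cyclic.
\end{lemma}

\begin{proof}
By duality and the local structure of $Y$, it is enough to show that for an
irreducible variety $S$, no point of $(Z\setminus Z^\circ)\times S$ is smooth
on $Z\times S$. The orbit $Z^1=\Gr_{(n-1,1,0,\dots,0)}$ has codimension $2$
and is dense in $Z\setminus Z^\circ$. The smooth locus is open and stable
under $L^+GL_d$. So if the claim is false, $(Z^\circ\cup Z^1)\times S'$ is
smooth for some non-empty open $S'\subset S$.

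On $Z^\circ$, the $n$ graded pieces of the $\pi$-adic filtration of
$\Lambda/A$ are isomorphic to a single line bundle $\N$. Hence
$\Lb_{\det}=\N^n$ on $Z^\circ$. On a smooth variety, line bundles and their
isomorphisms extend across closed subsets of codimension $2$. It follows that
$\Lb_{\det}$ is an $n$-th power on $Z^\circ\cup Z^1$.

Choose $A'\subset_{n-1}\Lambda$ with cyclic quotient. The lattices
$A\subset_1A'$ form a projective space $\PP^{d-1}\subset Z^\circ\cup Z^1$, on
which $\Lb_{\det}=\O(1)$. But $1$ is not divisible by $n$ in
$\Pic\PP^{d-1}=\Z[1/p]$.
\end{proof}

Our next aim is to show that $Y$ and $Y^*$ are determined by the singularity
of $X$ at $x$. We use a theorem of Cascini and Tanaka ([CT], Theorem 1.1):
{\it for a projective morphism of excellent schemes of characteristic $p$, a
line bundle which is semiample on every fiber is relatively semiample.}

\begin{lemma}\label{descent}
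Let $g:S'\to S$ be a projective birational morphism of normal varieties with
$R^1g_*\Q_\ell=0$. Let $\N$ be a line bundle on $S'$ of degree $0$ on every
curve contracted by $g$. Then a positive power of $\N$ comes from $S$.
\end{lemma}

\begin{proof}
We pass to models. Let $\Sigma$ be a geometric fiber. By specialization of
curves, $\N$ is numerically trivial on $\Sigma$. Since
$H^1(\Sigma,\Q_\ell)=0$, the reduced identity component of the Picard scheme
of $\Sigma$ has no abelian part and no toric part. It is therefore killed by a
power of $p$, and $\N|_\Sigma$ has finite order. By [CT], $\N$ is relatively
semiample. The morphism which it defines contracts the fibers of $g$, and the
claim follows.
\end{proof}

\begin{lemma}\label{Qfact}
Every variety $S$ which is \'etale over $Y\times\A^a$ is $\Q$-factorial.
\end{lemma}

\begin{proof}
The stalks of the intersection complexes on $\Gr$ are the same as in equal
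characteristic ([Z], \S2; see also [YZ]). So they satisfy parity vanishing,
and their total dimensions are weight multiplicities [L2]. The weight
multiplicities of a symmetric power of the standard representation are $1$.
Hence $Z$, $Z^*$ and $S$ are $\Q_\ell$-homology manifolds.

Let $\widetilde Y\to Y$ classify refinements of $A\subset\Lambda$ and
$A\subset L$ to chains with steps of length $1$. Then $\widetilde Y$ is an
iterated projective bundle, and so has a smooth model. Locally on $Y$ the
morphism is a product of two convolution morphisms. The direct image of the
constant sheaf under these is a sum of intersection complexes with even
shifts. Hence the base change $g:\widetilde S\to S$ has $R^1g_*\Q_\ell=0$.

Let $D$ be a Weil divisor on $S$, let $\widetilde D$ be its strict transform,
and let $E_i$ be the exceptional prime divisors of $g$. Since $S$ is a
homology manifold, $D$ has a class $[D]\in H^2(S,\Q_\ell)$. The class
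$g^*[D]-[\widetilde D]$ vanishes where $g$ is an isomorphism. By purity it is
of the form $\sum c_i[E_i]$ with $c_i\in\Q_\ell$. Thus the linear equations
$$\Big(\widetilde D+\sum c_iE_i\Big)\cdot\gamma=0
\qquad\mbox{for all contracted curves }\gamma$$
have a solution in $\Q_\ell$. Their coefficients are rational, so they have a
solution in $\Q$. By Lemma \ref{descent} a multiple of the resulting divisor
comes from a line bundle on $S$. Hence $D$ is $\Q$-Cartier.
\end{proof}

\begin{prop}\label{two}
Let $T$ be the henselization of $X\times\A^a$ at $(x,0)$. Then
$\Cl(T)_\Q\simeq\Q$, and $T$ has exactly two small modifications, namely the
base changes $Y_T$ and $Y^*_T$.
\end{prop}

\begin{proof}
The Iwahori orbits pave each $Z_j$ by affine spaces, and for $j\ge1$ exactly
one of them has dimension $1$. Hence $R^1f_*\Q_\ell=0$, and $H^2(Z,\Q_\ell)$
has dimension $1$. Fix a curve $\gamma\subset Z$. Let $D$ be a divisor on an
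\'etale neighborhood $U$ of $(x,0)$. Its strict transform on $Y_U$ is
$\Q$-Cartier by Lemma \ref{Qfact}. Taking the degree on $\gamma$, we obtain a
homomorphism
\begin{equation}\label{deg}
\deg:\Cl(T)_\Q\longrightarrow\Q,
\end{equation}
which is non-zero because $f$ is projective. Suppose that $\deg D=0$. Then
the class of the strict transform vanishes in the stalk $H^2(Z,\Q_\ell)$ of
$R^2f_*\Q_\ell$, and hence on all fibers after shrinking $U$. By Lemma
\ref{descent}, $D$ is then $\Q$-Cartier. So (\ref{deg}) is an isomorphism.

A small modification of $T$ is equal to
$\Proj\bigoplus_{j\ge0}\O_T(jD)$, where $D$ is the image of a relatively ample
divisor. The class of $D$ in $\Cl(T)_\Q$ is non-zero, and the modification
depends only on the ray which it spans. So there are at most two. Finally
$Y_T$ and $Y_T^*$ are distinct, because $\Gamma_x\to Z$ is not injective by
Lemma \ref{incidence}.
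\end{proof}

\section{Relation to projective geometry over $\O/\pi^n$}\label{projective}

Put $R=\O/\pi^n$, and let $\PP(R^d)$ be the set of direct summands of rank
one of $R^d$. We send $A\in Z^\circ(k)$ to the module of linear forms
$\Lambda\to R$ which vanish on $A$. This identifies $Z^\circ(k)$ with
$\PP(R^d)$. A point $B\in Z^{*\circ}(k)$ defines the hyperplane of forms
which vanish on $\pi^nB$. This identifies $Z^{*\circ}(k)$ with the set of
hyperplanes, that is, of direct summands of corank one. By Lemma
\ref{incidence}, $\Gamma_x$ induces the incidence relation between points and
hyperplanes.

We use the fundamental theorem of projective geometry in the form due to
Ojanguren and Sridharan [OS]: {\it let $R$, $R'$ be commutative rings and
$d\ge3$. Let $\alpha$ be a bijection between the free direct summands of rank
one of $R^d$ and those of $R'^d$, such that $l_1\subset l_2+l_3$ if and only
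if $\alpha l_1\subset\alpha l_2+\alpha l_3$. Then $\alpha$ is induced by a
bijection $R^d\to R'^d$ which is semilinear for a ring isomorphism
$\tau:R\to R'$.} Here $\tau$ is unique, and the semilinear map is unique up to
a unit.

We mark by a prime the objects attached to a second ring $\O'$.

\begin{lemma}\label{collineation}
Let $\alpha:Z\to Z'$ and $\alpha^*:Z^*\to Z'^*$ be isomorphisms such that
$\alpha\times\alpha^*$ maps $\Gamma_x$ onto $\Gamma'_{x'}$. Then $\alpha$ maps
$Z^\circ$ onto $Z'^\circ$, and is induced there by a semilinear bijection for
an isomorphism $\tau:R\to R'$. On $k$, the isomorphism $\tau$ induces an
integral power of Frobenius.
\end{lemma}

\begin{proof}
By Lemmas \ref{smoothlocus} and \ref{incidence} we obtain bijections on
points and on hyperplanes which preserve incidence in both directions. To
apply [OS], it suffices to see that $l_2+l_3$ is the intersection of the
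hyperplanes which contain $l_2$ and $l_3$.

Let $N$ be the module of linear forms vanishing on $l_2+l_3$. Since $R$ is
self-injective, $l_2+l_3$ is the common kernel of the elements of $N$. As
$d\ge3$, the theory of elementary divisors shows that $N$ contains a
unimodular form $\xi$. If $\xi'\in N$ is not unimodular, then $\xi+\xi'$ is.
So $N$ is generated by unimodular forms, as required.

After composing $\alpha$ with a linear map, we may assume that it applies
$\tau$ to each coordinate. Evaluating on the points $(1:[t]:0:\dots:0)$ and
reducing modulo $\pi'$, we see that the automorphism of $k$ induced by $\tau$
is a morphism $\A^1\to\A^1$. It is multiplicative and bijective, and so has
the form $t\mapsto t^{p^i}$ with $i\in\Z$.
\end{proof}

\begin{thm}\label{torelli}
If $(X_n(\O),x)$ and $(X_n(\O'),x')$ are smoothly equivalent, then
$\O/\pi^n\simeq\O'/\pi'^n$. If this holds for infinitely many $n$ which are
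not powers of $p$, then $\O\simeq\O'$.
\end{thm}

\begin{proof}
For suitable $a$ and $a'$, the henselizations $T$ and $T'$ of Proposition
\ref{two} are isomorphic. An isomorphism matches their small modifications.
After composing with duality if necessary, it lifts to isomorphisms
$Y_T\simeq Y'_{T'}$ and $Y_T^*\simeq Y'^*_{T'}$. These preserve $\Gamma$,
since closure commutes with smooth base change. Restricting to closed fibers
and applying Lemma \ref{collineation}, we obtain the first assertion.

Under the second hypothesis, $p$ has the same valuation $e\le\infty$ in $\O$
and in $\O'$. If $e=\infty$, both rings are $k[[t]]$. Otherwise let $Q$ be the
Eisenstein polynomial of $\pi$ over the $p$-typical Witt ring $W(k)$. An
isomorphism $\tau:\O/\pi^n\to\O'/\pi'^n$ is semilinear for an automorphism
$\sigma$ of $W(k)$, and a lift of $\tau(\pi)$ is a root of $\sigma(Q)$ modulo
$\pi'^n$. Take $n$ greater than $e$ and greater than twice the valuation of
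the derivative of $Q$ at $\pi$. Then Hensel's lemma gives a root of
$\sigma(Q)$ in $\O'$. This root is a uniformizer, and defines an isomorphism
$\O\to\O'$.
\end{proof}

\begin{Remark}\label{converse}
In the other direction, an isomorphism of $W(k)$-algebras
$\O/\pi^{2n}\simeq\O'/\pi'^{2n}$ induces an isomorphism
$X_n(\O)\simeq X_n(\O')$. Indeed, after multiplication by $\pi^n$, the
variety $X_n$ is the target of a convolution morphism for $2n$ minuscule
coweights of the form $(1^r,0^{d-r})$. All lattices which occur contain
$\pi^{2n}\Lambda$. So the convolution variety and its partition into fibers
depend only on $\O/\pi^{2n}$. They determine the target, as in the proof of
Theorem \ref{model}.
\end{Remark}

\section{Relation to the nilpotent variety}\label{nilpotent}

By a {\it cone} we mean the perfection $C$ of $\Spec\mathcal A$, where
$\mathcal A=\bigoplus_{i\ge0}\mathcal A_i$ is a finitely generated graded
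algebra with $\mathcal A_0=k$. The action of $\Gm$ extends to a morphism
$\A^1\times C\to C$ which sends $0\times C$ to the vertex $0$. A pointed
variety is {\it conical} if it is smoothly equivalent to some $(C,0)$.

In equal characteristic, a Schubert variety is near each point the product of
a cell and a transversal slice with a contracting action of $\Gm$ [KL]. So it
is conical at each point. The same follows for nilpotent orbit closures for
$GL_r$, which are open subsets of such Schubert varieties [L1]. Theorem C is
therefore a consequence of the following statement.

\begin{thm}\label{noncon}
If $p\notin\pi^n\O$, then $(X_n(\O),x)$ is not conical.
\end{thm}

The proof occupies the rest of this section. We assume that $(X,x)$ is
conical, for the moment with no hypothesis on $\O$. The product of a cone with
an affine space is a cone. So for some $a$ the scheme $T$ of Proposition
\ref{two} is the henselization of a cone $C$ at its vertex. Then $C$ is normal
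and irreducible, and we may take $\mathcal A$ to be a normal domain.

\begin{lemma}\label{algebraize}
There is a $\Gm$-equivariant small modification $\widetilde C\to C$ whose
base change to $T$ is $Y_T$. It admits an equivariant closed embedding into
$C\times\PP(E)$, for a representation $E$ of $\Gm$.
\end{lemma}

\begin{proof}
In this proof we work with the model $\Spec\mathcal A$, again denoted $C$.
We first find a $\Gm$-stable divisor on $C$ of non-zero degree (\ref{deg}),
by degenerating a divisor to its initial ideal.

Let $(U,u)$ be an affine \'etale neighborhood of the vertex whose perfection
is \'etale over $X\times\A^a$, with $u$ the only point over the vertex. We may
assume that $U$ carries a prime divisor $D$ with $\deg D\ne0$. Put
$$S=\{(t,u_1,u_2)\in\A^1\times U\times U;\ t\cdot u_1=u_2\mbox{ in }C\}.$$
Then $S$ is \'etale over $\A^1\times U$ through $(t,u_1)$, and has the
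section $s(t)=(t,u,u)$. Let $\D$ be the closure of the divisor
$\{t\ne0,\ u_2\in D\}$. Form the base change $Y_S$ of $Y$ by means of $u_1$.
By Lemma \ref{Qfact}, the strict transform of $\D$ on $Y_S$ is $\Q$-Cartier.
Its degree on the curve $\gamma\times s(t)$ is independent of $t$.

The diagonal $U$ is open in the fiber $S_1$, and meets $\D$ in $D$. So this
degree is non-zero. The fiber $S_0$ is also $U$, and $Y_U\to U$ is small. It
follows that some irreducible component of $\D\cap S_0$ through $u$ is a
divisor of non-zero degree.

The completed local ring of $S$ at $s(0)$ is $\widehat{\mathcal A}[[t]]$. In
it, the ideal of $\D$ is the $t$-saturation of the ideal generated by the
series $\sum t^ih_i$, where $\sum h_i$ runs through the ideal of $D$ and
$h_i\in\mathcal A_i$. These series are invariant under the action of
$k^\times$ for which $t$ has weight $-1$. Hence the ideal of $\D\cap S_0$ in
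$\widehat{\mathcal A}$ is stable under $k^\times$, and so is generated by a
homogeneous ideal of $\mathcal A$. The minimal primes of the latter are
homogeneous, and homogeneous primes remain prime in $\widehat{\mathcal A}$.
We obtain a $\Gm$-stable divisor $D_0$ on $C$ with $\deg D_0\ne0$.

Changing its sign if necessary, we may assume that the strict transform of
$D_0$ is ample on $Y_T$. The algebra
$\mathcal R=\bigoplus_{j\ge0}H^0(C,\O(jD_0))$ is then finitely generated after
base change to $T$, say by its terms with $j\le j_0$. Each term is a finite
graded $\mathcal A$-module, and such a module is zero if it is zero at the
vertex. So $\mathcal R$ itself is generated by its terms with $j\le j_0$. We
take $\widetilde C=\Proj\mathcal R$. Homogeneous generators of a sufficiently
divisible term give the embedding.
\end{proof}

The fiber of $\widetilde C$ over the vertex is $Z$, which thus acquires an
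action of $\Gm$. For every $y\in\widetilde C(k)$, the limit
$\lim_{t\to0}t\cdot y$ exists and lies in $Z$. The two lemmas which follow
contradict each other when $p\notin\pi^n\O$, and so they prove Theorem
\ref{noncon}.

\begin{lemma}\label{inner}
Assume that $p\notin\pi^n\O$. Then $\lim_{t\to0}t\cdot z$ lies in $Z^\circ$
for a general point $z\in Z$.
\end{lemma}

\begin{proof}
The group $k^\times$ acts on $T$ and preserves $Y_T$. By Proposition
\ref{two} it also preserves $Y^*_T$, and hence $\Gamma_x$. By Lemma
\ref{collineation} it acts on $Z^\circ(k)=\PP(R^d)$ through a homomorphism
$$k^\times\longrightarrow PGL_d(R)\rtimes\mathrm{Aut}(R).$$

We claim that the component $t\mapsto\tau_t$ in $\mathrm{Aut}(R)$ is trivial.
On $k$ each $\tau_t$ is a power of Frobenius, and hence the identity, since
$k^\times$ is divisible. Let $e<n$ be the valuation of $p$, and let $\tau$ be
an automorphism of $R$ which is the identity on $k$. It acts on
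$\pi R/\pi^2R$ by a scalar $\zeta$. Since it fixes $p$, and $p\ne0$ in $R$, we
have $\zeta^e=1$. If $\zeta=1$, then $\tau$ is trivial on all
$\pi^iR/\pi^{i+1}R$, and so $\tau^{p^n}=1$. Hence these automorphisms form a
group of finite exponent, and the claim follows from divisibility again.

So $\Gm$ acts through a homomorphism to the Greenberg transform $PGL_d(R)$.
This homomorphism is a morphism of varieties, because $PGL_d(R)$ acts simply
transitively on projective frames. Its image is a torus, which we may
conjugate into the maximal torus of diagonal Teichm\"uller matrices. The
action is then
$$t\cdot(z_1:\dots:z_d)=([t]^{m_1}z_1:\dots:[t]^{m_d}z_d),
\qquad m_i\in\Z[1/p].$$
We may assume that the smallest $m_i$ is $0$. If all $z_i$ are units, the
right hand side is still a point of $\PP(R^d)$ for $t=0$.
\end{proof}

\begin{lemma}\label{outer}
For arbitrary $\O$, the limit $\lim_{t\to0}t\cdot z$ lies outside $Z^\circ$
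for a general point $z\in Z$.
\end{lemma}

\begin{proof}
We use the embedding of Lemma \ref{algebraize}. Write $v=\sum v_i$ for the
weight decomposition in $E$, and let $i_0$ be the least index such that
$v_{i_0}$ is not identically zero on $\widetilde C$. On the open set where
$v_{i_0}\ne0$, the limit is given by the morphism $r(y)=(0,[v_{i_0}])$ to
$Z$. This open set contains the image of $r$, and so meets $Z$. Put
$\Omega=r^{-1}(Z^\circ)$. We must show that the open set $\Omega$ does not
meet $Z$. Suppose that it does.

\smallskip
{\it Choice of a fiber.} The triples $A\subset_1A'$, $(A',L)\in Y_{n-1}$ form
a projective bundle over $Y_{n-1}$. This is an irreducible variety whose image
in $Y$ contains $Z$. Passing to a common \'etale neighborhood of $C$ and
$X\times\A^a$, we find a point $c_0\in C(k)$ whose fiber $P\subset\widetilde C$
meets $\Omega$, and is identified with $f^{-1}(L)$ for some $L$ in the open
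orbit of $X_{n-1}$. In a suitable basis of $\Lambda$,
$$L=\langle\pi^{1-n}e_1,\pi^{n-1}e_2,e_3,\dots,e_d\rangle,\qquad
P=\{A\subset_1\langle e_1,\pi^{n-1}e_2,e_3,\dots,e_d\rangle\}
\simeq\PP^{d-1}.$$
A module of length $n$ fails to be cyclic exactly when it is killed by
$\pi^{n-1}$. So by Lemma \ref{smoothlocus}, the singular locus of
$\widetilde C$ meets $P$ in the two distinct hyperplanes
$\{\pi^{n-1}e_2\in A\}$ and $\{e_1\in A\}$. On their complement $P^\circ$
there is a non-constant invertible function $\phi$.

\smallskip
{\it Degeneration of the fiber.} Let $\Delta$ be the spectrum of the
perfection of $k[[t]]$, with generic point $\eta$. The orbit
$t\mapsto t\cdot c_0$ defines a morphism $\Delta\to T$, and hence a family of
lattices $L_\Delta$ with closed fiber $\Lambda$. The action of $\Gm$
identifies $P\times\eta$ with the generic fiber of
$\widetilde C_\Delta=Y_\Delta$. Under this identification, $P^\circ\times\eta$
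is the inverse image of the smooth locus.

This generic fiber has dimension $d-1$, so $L_\eta\in X^{(n-1)}$. By the
properness of $Y_{n-1}$, the lattice $L_\eta\cap\Lambda$ extends to a family
$A'$ over $\Delta$. Then
$$\Pi=\{A\subset_1A'\}\simeq\PP^{d-1}_\Delta$$
is closed in $Y_\Delta$ and has the same generic fiber. For
$y\in(P\cap\Omega)(k)$, the orbit $t\mapsto t\cdot y$ is therefore a section
$s_y$ of $\Pi$. Its closed point is $r(y)\in Z^\circ$.

In particular $\Lambda/A'$ is cyclic at the closed point of $\Delta$. So
multiplication by $\pi^{n-1}$, as a map
$$\Lambda/\pi\Lambda\to A'/\pi A',\qquad\mbox{resp.}\qquad
L_\Delta/\pi L_\Delta\to A'/\pi A',$$
has rank one at both points of $\Delta$. Let $\xi_1$, resp.\ $\xi_2$, be a
generator of the image. The two maps agree at the closed point, so we may
assume that $\xi_1$ and $\xi_2$ have the same non-zero reduction. They are
linear forms on $\Pi$. By Lemma \ref{smoothlocus}, the inverse image in $\Pi$
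of the smooth locus is $\{\xi_1\xi_2\ne0\}$.

\smallskip
{\it Conclusion.} The function $\phi$ is a unit on
$P^\circ\times\eta=\{\xi_1\xi_2\ne0\}\subset\PP^{d-1}_\eta$. Hence
$$\phi=b\cdot(\xi_1/\xi_2)^m,\qquad b\in k(\eta)^\times,\quad m\in\Z[1/p].$$
For $y\in(P\cap\Omega)(k)$ the section $s_y$ lies in $\{\xi_1\xi_2\ne0\}$,
because its closed point does. Along $s_y$ the function $\xi_1/\xi_2$ is a
unit with residue $1$, while $\phi$ is the constant $\phi(y)$. So $b$ is a
unit with residue $\phi(y)$. Thus $\phi$ is constant on the dense open subset
$P\cap\Omega$ of $P$, which is a contradiction.
\end{proof}

\begin{Remark}
For $\O=k[[\pi]]$ the contracting action is loop rotation, which acts on
$\PP(R^d)$ through the automorphisms $\pi\mapsto\zeta\pi$ of $R$. The proof
shows that no other action can take its place when these automorphisms are
missing. If $e$ denotes the valuation of $p$ in $\O$, then $(X_n,x)$ is not
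conical for $e<n$, and by Remark \ref{converse} it is conical for $e\ge2n$.
We do not know what happens for $n\le e<2n$.
\end{Remark}

\end{document}
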